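\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}[1]{\left\|#1\right\|}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Sharp decay for planar steady flows]{Sharp decay for planar steady Navier--Stokes flows with a nonzero net force}
\author{Claude}
\date{Autonomous unpublished manuscript}

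\begin{abstract}
We study steady Navier--Stokes flows on $\R^2$ which are at rest at infinity and are driven by a compactly supported force with nonzero mean. Because of the Stokes paradox this problem is not perturbative, even for small forces. Formal asymptotics and numerical simulations predict a jet whose velocity decays like $|z|^{-1/3}$. We prove this rate for mirror-symmetric forces which either are small, or are of arbitrary size and have a curl of one sign on each side of the axis. For such forces, symmetric solutions satisfying the energy inequality exist, every one of them is $O(|z|^{-1/3})$, and none of them decays with a larger exponent. The proof rests on a pointwise positive interaction kernel for vorticity in a half-plane, and on a quantitative form of the Prandtl--Batchelor principle.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the steady flow generated by a localized force in a planar fluid at rest at infinity:
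\begin{equation}\label{eq:NS}
\begin{cases}
-\Delta u+(u\cdot\nabla)u+\nabla p=f, & z=(x,y)\in\R^2,\\
\div u=0, & z\in\R^2,\\
u(z)\to0, & |z|\to\infty.
\end{cases}
\end{equation}
The force $f\in C_c^\infty(\R^2)$ is given. A \emph{$D$-solution} is a smooth solution with $\nabla u\in L^2(\R^2)$. A vector field is \emph{symmetric} if its first component is even in $y$ and its second component is odd in $y$. For symmetric $f$ the net force is
\[
\int_{\R^2}f\,dz=(F,0).
\]
If $F\neq0$, the solution of the linearized equations grows logarithmically. Any decay of $u$ must then be produced by the nonlinear term, however small $f$ is. Our purpose is to determine the rate of this decay.

\subsection{Earlier work}
In dimensions $n\geq3$, the response to a small force can be described in scaling critical spaces. The plane is different. Fujii \cite{Fuj} showed that \eqref{eq:NS} is ill-posed in $\dot B^{2/p-1}_{p,1}(\R^2)$, and Fujii--Tsurumi \cite{FT} showed that small decaying forces in $\dot B^{2/p-3}_{p,1}(\R^2)$ can make the time-dependent flow oscillate forever. These results lead one to ask what a forced planar flow looks like when the critical theory does not apply. The most basic instance is a localized force with $F\ne0$. Such a force belongs to none of the spaces $\dot B^{2/p-3}_{p,q}(\R^2)$, since its dyadic blocks have weighted norm comparable to $2^{-j}|F|$ as $j\to-\infty$.

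In three dimensions the corresponding question has a complete answer for small data: the flow decays like $|z|^{-1}$ and is asymptotic to a Landau solution, by Korolev--\v{S}ver\'ak \cite{KS}. In two dimensions, the general theory of solutions with finite Dirichlet integral is due to Gilbarg--Weinberger \cite{GW78}, Amick \cite{Ami} and Korobkov--Pileckas--Russo \cite{KPR}. It gives a uniform limit at infinity and $\curl u=o(|z|^{-3/4})$. When the limit is zero, it gives no rate for the velocity. Guillod--Korobkov--Ren \cite{GKR} solved \eqref{eq:NS} for every compactly supported force of zero mean, and asked for decay estimates. The perturbative constructions that come with a rate, such as \cite{Yam,HW,Gui}, also have zero net force. See \cite{KR} for a survey.

For $F>0$, Guillod--Wittwer \cite{GuW} conjectured, on the basis of matched asymptotics and simulations, that for a large class of forces there is a solution whose far field is the jet of Schlichting and Bickley \cite{Sch,Bic}. Near the positive $x$-axis, the stream function of this jet is
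\begin{equation}\label{eq:Bickley}
6\mathsf a\,x^{1/3}\tanh\big(\mathsf a\,y\,x^{-2/3}\big),\qquad 48\mathsf a^3=F .
\end{equation}
We know of no published decay rate for \eqref{eq:NS} with $F\neq0$.

\subsection{Main result}
We write $\omega=\curl u=\partial_xu_2-\partial_yu_1$, and $\psi$ for the stream function, so that $u=(\partial_y\psi,-\partial_x\psi)$ and $\psi(0)=0$.

\begin{thm}\label{thm:main}
Let $f\in C_c^\infty(\R^2)$ be symmetric with $F\neq0$. There is $\delta_0=\delta_0(f)>0$ with the following property. Assume either \textup{(1)} or \textup{(2)}:
\begin{enumerate}
\item[\textup{(1)}] $0<\delta\leq\delta_0$;
\item[\textup{(2)}] $0<\delta<\infty$, and $F\,y\curl f\geq0$ on $\R^2$.
\end{enumerate}
Then \eqref{eq:NS} with the force $\delta f$ has a symmetric $D$-solution such that
\begin{equation}\label{eq:EI}
\int_{\R^2}|\nabla u|^2\,dz\leq\delta\int_{\R^2}f\cdot u\,dz .
\end{equation}
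Every such solution satisfies \eqref{eq:EI} with equality. Moreover, for all $z\in\R^2$ and $r\geq1$,
\begin{equation}\label{eq:rates}
\begin{gathered}
|u(z)|\leq\frac{C}{(1+|z|)^{1/3}},\qquad |\omega(z)|\leq\frac{C}{1+|z|},\\
|\psi(z)|\leq C|y|^{1/2},\qquad\int_{|z|>r}|\nabla u|^2\,dz\leq\frac{C}{r^{1/3}},
\end{gathered}
\end{equation}
while
\begin{equation}\label{eq:sharp}
\limsup_{|z|\to\infty}|z|^{\alpha}|u(z)|=\infty\qquad\text{for every }\alpha>1/3 .
\end{equation}
\end{thm}

\begin{rem}
We add some comments on this statement.
\begin{enumerate}
\item Each of the four exponents in \eqref{eq:rates} is that of the jet \eqref{eq:Bickley}. The solution is not assumed to be close to this jet, or to decay at any rate.
\item Case (2) contains the forces $\phi(|z|)e_1$ with $\phi$ nonincreasing, of any amplitude. These are the smoothed point forces, whose three-dimensional counterparts generate Landau's jet.
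\item The estimates only use that $\omega$ has one sign in the upper half-plane near infinity; see Theorem \ref{thm:velocity}. They therefore also hold for symmetric exterior flows with zero flux and this property. Indeed, cutting off the stream function turns such a flow into a solution of \eqref{eq:NS}.
\item We do not prove convergence to the profile \eqref{eq:Bickley}. The lower bound \eqref{eq:sharp} concerns the exponent only. Symmetry is used in an essential way.
\end{enumerate}
\end{rem}

\subsection{Strategy}
Under the assumptions of Theorem \ref{thm:main}, the vorticity is nonnegative in the upper half-plane outside a disk, up to a reflection. The proof has three parts.

First, we test the vorticity equation with the angle $\arg(z-a)$ seen from a point $a$ of the axis. After symmetrization, the nonlinear term is a double integral with an explicit nonnegative kernel. If $a$ lies upstream, the viscous term has the same sign. This gives an inequality of Morawetz type, which says roughly that no more momentum crosses a large circle than the force supplies. Symmetrized vortex interactions have been used to obtain monotone quantities for the Euler equations by Iftimie--Sideris--Gamblin \cite{ISG} and Iftimie--Lopes Filho--Nussenzveig Lopes \cite{ILN}, and we borrow that idea.

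The kernel degenerates for pairs of vortices lying above one another, so it does not control the kinetic energy. In the second part we show that it does control the flow on most circles. Good circles go back to \cite{GW78}. On ours, an interpolation argument in the spirit of Nash \cite{Nas} gives a contracting recursion for the maximum of the vorticity.

The third part rules out small fast vortices, which the preceding bounds still allow. We prove that $\omega\leq C\psi^{-3}$. The reason is that vorticity cannot vary much along a wide band of streamlines, which is the principle of Prandtl and Batchelor \cite{Bat}. We make it quantitative by means of paths furnished by the maximum principle, a device used extensively by Amick \cite{Ami}.

\subsection{Plan and notation}
Section \ref{sec:pre} contains the interaction inequality. The vorticity is estimated in Section \ref{sec:vort} and the velocity in Section \ref{sec:vel}. In Section \ref{sec:proof} we verify the sign condition and construct solutions.

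We identify $\R^2$ with $\mathbb C$ and the $x$-axis with $\R$, and put $\Pi=\{y>0\}$. The disk of radius $r$ about $b$ is $B(b,r)$. We set $B_r=B(0,r)$ and $S_r=\partial B_r$, and a superscript $+$ denotes intersection with $\Pi$. The mean of $u$ over $S_r$ is $\bar u(r)$. We fix a smooth radial $\chi$ with $\mathbf 1_{B_1}\leq\chi\leq\mathbf 1_{B_2}$ and write $\chi_\rho=\chi(\cdot/\rho)$. Positive constants $c$ and $C$ may change from line to line.

\section{Preliminaries}\label{sec:pre}

\subsection{The vorticity formulation}
For use in the construction of solutions, we consider in this section the slightly more general system
\begin{equation}\label{eq:gen}
-\Delta u+\tau(u\cdot\nabla)u+\varepsilon u+\nabla p=f,\qquad\div u=0,\qquad\lim_{|z|\to\infty}u(z)=0,
\end{equation}
with $0<\tau\leq1$ and $0\leq\varepsilon\leq1$. Let $u$ be a symmetric $D$-solution. The functions $\psi$, $\omega$ and $g=\curl f$ are odd in $y$, and
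\begin{equation}\label{eq:vort}
-\Delta\psi=\omega,\qquad-\Delta\omega+\tau u\cdot\nabla\omega+\varepsilon\omega=g .
\end{equation}
Since $u$ is bounded and $\omega\in L^2$, interior estimates give $\omega\to0$ at infinity. Testing \eqref{eq:vort} with $\chi_\rho^2\omega$, letting $\rho\to\infty$, and using Hardy's inequality, we get
\begin{equation}\label{eq:Hardy}
\n{\nabla\omega}_{L^2}\leq\n f_{L^2},\qquad\n{\omega/y}_{L^2}\leq2\n f_{L^2}.
\end{equation}
Our standing hypothesis is
\begin{equation}\label{H}
\supp f\subset B_1,\qquad\omega\geq0\quad\text{in }\Pi\setminus B_1. \tag{H}
\end{equation}
It implies $\partial_y\omega(x,0)\geq0$ for $|x|>1$. On $\Pi$ we write $\omega=\omega_0+\omega_1$, where $\omega_0=\omega\mathbf 1_{B_1^+}$ and $\omega_1\geq0$.

The Green function of $\Pi$ satisfies
\[
G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big),\qquad|\nabla_zG(z,z')|=\frac{y'}{\pi|z-z'||z-\bar z'|}.
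\]
For a function $\mu$ on $\Pi$, let $G\mu$ be its Green potential and $u[\mu]=(\partial_y,-\partial_x)G\mu$.

\begin{lemm}\label{lem:BS}
Under \eqref{H} we have $\psi=G\omega$ in $\Pi$, and
\begin{equation}\label{eq:mean}
\bar u_1(r)=\frac1\pi\int_{\Pi\setminus B_r}\frac{y\,\omega}{|z|^2}\,dz\qquad(r\geq1).
\end{equation}
In particular, $m:=\int_\Pi y|z|^{-2}\omega_1\,dz$ is finite.
\end{lemm}

\begin{proof}
In polar coordinates, $\partial_ru_1=-\omega\sin\theta-r^{-1}\partial_\theta u_2$. Averaging in $\theta$ and integrating from $r$ to $\infty$ gives \eqref{eq:mean}. Hence $G\omega$ is well defined, and $\int_0^\pi|G\omega(re^{i\theta})|\sin\theta\,d\theta=o(r)$. Also $\psi=o(|z|)$. The odd extension of $\psi-G\omega$ is harmonic, and these bounds force all its Fourier coefficients to vanish.
\end{proof}

Since $\omega_0$ is bounded, we have in $\Pi$
\begin{equation}\label{eq:om0}
\psi\geq G\omega_1-\frac{Cy}{1+|z|^2},\qquad|u[\omega_0](z)|\leq\frac C{1+|z|^2},
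\end{equation}
with $C$ depending on $u$. Next, let $b\in\R$, $d>0$ and $z\in B^+(b,3d)$. If $|z'-z|\geq d/2$, then $|z-\bar z'|\geq|z-z'|\geq c(d+|z'-b|)$. Therefore
\begin{equation}\label{eq:split}
|u[\omega_1](z)|\leq C\sum_{k\geq0}\frac1{(2^kd)^{2}}\int_{B^+(b,2^kd)}y'\omega_1\,dz'+\int_{B^+(z,d/2)}\frac{\omega_1(z')}{|z-z'|}\,dz'.
\end{equation}

\subsection{The interaction inequality}
For $a\in\R$, let $\theta_a(z)=\arg(z-a)\in(0,\pi)$ on $\Pi$, and define
\begin{gather*}
T_a(z,z')=\frac1{2\pi}\,\frac{yy'}{|z-a|^2|z'-a|^2}\,\frac{\big(|z-a|^2-|z'-a|^2\big)^2}{|z-z'|^2|z-\bar z'|^2}\geq0,\\
Q_a[\mu]=\iint_{\Pi\times\Pi}T_a(z,z')\mu(z)\mu(z')\,dz\,dz'.
\end{gather*}
The triangle inequality gives
\begin{equation}\label{eq:Tup}
T_a(z,z')\leq\frac{yy'}{2\pi|z-\bar z'|^2}\Big(\frac1{|z-a|}+\frac1{|z'-a|}\Big)^2 .
\end{equation}

\begin{lemm}\label{lem:kernel}
Let $\mu$ be bounded with bounded support.
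\begin{enumerate}
\item[\textup{(1)}] We have $-\int_\Pi\mu\,u[\mu]\cdot\nabla\theta_a\,dz=Q_a[\mu]$.
\item[\textup{(2)}] If $\mu\geq0$ and $\mu=0$ outside $B_R$, then
$\big(\int_\Pi\mu\,dz\big)^2\leq CR\int_\R Q_a[\mu]\,da$.
\item[\textup{(3)}] Let $z,z'\in B_R^+$ and $T^*=T_{-10R}+T_{-20R}$. Then
\begin{gather*}
T^*\geq c\,\frac{yy'}{R^4},\qquad T^*\geq c\,\frac{yy'}{R^2|x-x'|^2}\quad\text{if }|x-x'|\geq y+y',\\
T_a\leq C\frac{R^2}{a^2}T^*\quad\text{if }|a|\geq10R .
\end{gather*}
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Write $z-a=re^{i\alpha}$, $z'-a=r'e^{i\alpha'}$ and $\kappa=\frac12(r/r'+r'/r)$. Then $-u[\mu]\cdot\nabla\theta_a=r^{-1}\partial_rG\mu$. After symmetrization, the kernel is therefore $\frac12(r^{-1}\partial_r+r'^{-1}\partial_{r'})G$. Now
\[
G=\frac1{4\pi}\log\frac{\kappa-\cos(\alpha+\alpha')}{\kappa-\cos(\alpha-\alpha')},\qquad
\partial_\kappa G=-\frac{2rr'yy'}{\pi|z-z'|^2|z-\bar z'|^2},
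\]
and $(r^{-1}\partial_r+r'^{-1}\partial_{r'})\kappa=-(r^2-r'^2)^2/(2r^3r'^3)$. Multiplying these gives $T_a$.

(2) As $L\to\infty$, the integral $\int_{-L}^L\nabla\theta_a\,da$ tends to $(-\pi,0)$ uniformly on $B_R^+$. By (1) and an integration by parts,
\[
\int_\R Q_a[\mu]\,da=\pi\int_\Pi\mu\,\partial_yG\mu\,dz=\frac\pi2\int_\R u_1[\mu](a,0)^2\,da .
\]
Moreover $u_1[\mu](a,0)=\pi^{-1}\int_\Pi y|z-a|^{-2}\mu\,dz$. Every point of $B_R^+$ sees $[-R,R]$ under an angle at least $\pi/2$, so $\int_{-R}^Ru_1[\mu](a,0)\,da\geq\frac12\int_\Pi\mu\,dz$. The Cauchy--Schwarz inequality gives the claim.

(3) The function $n(a)=|z-a|^2-|z'-a|^2=(x-x')(x+x'-2a)+y^2-y'^2$ is affine in $a$. Hence $n(-10R)^2+n(-20R)^2$ is comparable to
\[
E=R^2(x-x')^2+(y^2-y'^2)^2,
\]
and $n(a)^2\leq C(a/R)^2E$ for $|a|\geq10R$. On the other hand,
\[
|z-z'|^2|z-\bar z'|^2=(x-x')^4+2(x-x')^2(y^2+y'^2)+(y^2-y'^2)^2 .
\]
This is at most $CE$, and it is at most $4(x-x')^4$ if $|x-x'|\geq y+y'$. The three inequalities follow.
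\end{proof}

\begin{prop}\label{prop:Mor}
Assume \eqref{H}. For $a\leq-2$ we have $Q_a[\omega_1]\leq\mathcal M/|a|$, where
\begin{equation}\label{eq:M}
\mathcal M=C\big(\tau^{-1}\n f_{L^2}+\n f_{L^2}^2+m\n f_{L^2}\big)
\end{equation}
and $C$ is absolute. If $\tau=1$ and $\varepsilon=0$, then for $a\geq2$,
\begin{equation}\label{eq:down}
Q_a[\omega_1]\leq\pi\int_a^\infty\partial_y\omega(x,0)\,dx+\frac{\mathcal M}a .
\end{equation}
\end{prop}

\begin{proof}
Let $a\leq-2$ and $\phi=\theta_a\chi_\rho$ with $\rho\geq4|a|$. We multiply \eqref{eq:vort} by $\phi$ and integrate over $\Pi$. The point $a$ causes no difficulty, since $\theta_a$ is bounded and harmonic and $\omega=O(y)$. We find
\[
\int_\Pi g\theta_a\,dz=\pi\int_{-\infty}^a\chi_\rho\partial_y\omega(x,0)\,dx-\int_\Pi\omega\,(\Delta\phi+\tau u\cdot\nabla\phi-\varepsilon\phi)\,dz .
\]
The terms containing derivatives of $\chi_\rho$ tend to zero as $\rho\to\infty$, because $\omega\in L^2$ and $u\to0$.

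Write $u=u[\chi_\rho\omega]+v$, and put $m_\rho=\int_{\Pi\setminus B_\rho}y|z|^{-2}\omega\,dz$, which tends to zero. On $B_{\rho/2}^+$ we have $|v_1|\leq Cm_\rho$ and $|v_2|\leq Cm_\rho y/\rho$, hence $|v\cdot\nabla\theta_a|\leq Cm_\rho y|z-a|^{-2}$. On $B_{2\rho}^+\setminus B_{\rho/2}$ we have $|\nabla\theta_a|\leq C/\rho$, and the $L^2$ norm of $v$ there is at most $C\rho\,(m_\rho+\n\omega_{L^2(|z|>\rho)})$. Thus $\int_\Pi\chi_\rho\omega\,v\cdot\nabla\theta_a\,dz\to0$. Lemma \ref{lem:kernel}(1) now yields
\begin{equation}\label{eq:identity}
\pi\int_{-\infty}^a\chi_\rho\partial_y\omega(x,0)\,dx+\tau Q_a[\chi_\rho\omega]+\varepsilon\int_\Pi\omega\phi\,dz=\int_\Pi g\theta_a\,dz+o(1).
\end{equation}
The first term is nonnegative. On $B_1^+$ we have $\theta_a\leq Cy/|a|$ and $|\nabla\theta_a|\leq C/|a|$. Hence $|\int_\Pi g\theta_a\,dz|\leq C\n f_{L^2}/|a|$. By \eqref{eq:Hardy}, the third term is at least $-C\n f_{L^2}/|a|$.

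It remains to remove $\omega_0$ from $Q_a$. For $z\in B_1^+$ and $|a|\geq2$, we use \eqref{eq:Tup} and $|z-a|\leq|z'-a|+|z-\bar z'|$ to get
\[
T_a(z,z')\leq\frac{Cyy'}{a^2}\Big(\frac1{|z-\bar z'|^2}+\frac1{|z'-a|^2}\Big).
\]
By \eqref{eq:Hardy} and the Cauchy--Schwarz inequality,
\[
\int_{B_1^+}\frac{y|\omega|\,dz}{|z-\bar z'|^2}\leq\frac{C\n f_{L^2}}{1+|z'|^2},\qquad
\int_\Pi\Big(\frac{y'|\omega|}{1+|z'|^2}+\frac{y'|\omega|}{|z'-a|^2}\Big)dz'\leq C\big(m+|a|\n f_{L^2}\big).
\]
For the second bound, treat $B_{2|a|}^+$ and its complement separately. Consequently
\[
\big|Q_a[\chi_\rho\omega]-Q_a[\chi_\rho\omega_1]\big|\leq C|a|^{-1}\n f_{L^2}\big(m+\n f_{L^2}\big).
\]
The first assertion follows from \eqref{eq:identity} and Fatou's lemma.

For $a\geq2$ we use $\pi-\theta_a$ in place of $\theta_a$. In \eqref{eq:identity}, the boundary integral is then taken over $(a,\infty)$ and $Q_a$ appears with the opposite sign. The same estimates give \eqref{eq:down}.
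\end{proof}

Combining this with Lemma \ref{lem:kernel}(3), we obtain the following.

\begin{cor}\label{cor:Mor}
Assume \eqref{H}. For $R\geq1$, with an absolute constant $C$,
\begin{gather}
\int_{B_R^+}y\,\omega_1\,dz\leq C\mathcal M^{1/2}R^{3/2},\label{eq:impulse}\\
\iint_{\substack{z,z'\in B_R^+\\|x-x'|\geq y+y'}}\frac{yy'\,\omega_1(z)\omega_1(z')}{|x-x'|^2}\,dz\,dz'\leq C\mathcal MR .\label{eq:bilinear}
\end{gather}
\end{cor}

\section{Decay of the vorticity}\label{sec:vort}
In this section and the next, $u$ is a symmetric $D$-solution of \eqref{eq:NS} satisfying \eqref{H}, and constants may depend on $u$ and $f$. The goal of this section is the following result.

\begin{thm}\label{thm:vort}
We have $|\omega(z)|\leq C(1+|z|)^{-1}$, and $\int_{B_R^+}|\omega|\,dz\leq CR^{2/3}$ for $R\geq1$.
\end{thm}

\subsection{Good circles}
Set
\[
N(R)=\frac1R+\sup_{\Pi\setminus B_R}\omega,\qquad h=h(R)=N(R)^{-2/3}.
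\]
We only consider $R$ so large that $1\leq h\leq R^{2/3}$. For a jet carrying unit momentum, with vorticity of size $N$, the width would be $h$ and the velocity $h^{-1/2}$. The next proposition recovers this velocity on most circles.

\begin{prop}\label{prop:good}
There is a measurable set $\G\subset[2R,3R]$ with $|\G|\geq3R/4$ such that
\begin{equation}\label{eq:good}
\int_{S_\rho^+}\omega\,dl+\sup_{S_\rho}|u|\leq Ch^{-1/2}\qquad\text{for all }\rho\in\G .
\end{equation}
The constant $C$ is independent of $R$.
\end{prop}

\begin{proof}
Put $d_j=2^jh$ for $j\geq0$.

\smallskip\noindent
\emph{Step 1. Half-disks at the ends of the circle.}
We show that, for $\rho\in[2R,3R]$ outside a set of measure $R/8$,
\begin{equation}\label{eq:G1}
\int_{B^+(\pm\rho,d_j)}y\,\omega_1\,dz\leq C2^{j/8}d_j^{3/2}\qquad\text{for all }j\geq0 .
\end{equation}
Let $\epsilon_0>0$ be a small constant. For $d_j>\epsilon_0R$, \eqref{eq:G1} follows from \eqref{eq:impulse}.

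Let $d=d_j\leq\epsilon_0R$, and consider the boxes $[id,(i+1)d)\times(0,d)$, $i\in\mathbb Z$, whose bases lie in $[-4R,4R]$. Call a box bad if the integral of $y\omega_1$ over it exceeds $\Lambda d^{3/2}$. Let $i_1<\dots<i_n$ be the indices of the bad boxes, and suppose $n>3$. Points in the boxes $i_k$ and $i_{k+3}$ satisfy
\[
y+y'\leq|x-x'|\leq2(i_{k+3}-i_k)d,
\]
and $\sum_k(i_{k+3}-i_k)\leq24R/d$. Hence \eqref{eq:bilinear} and Jensen's inequality give
\[
CR\geq\Lambda^2d\sum_{k=1}^{n-3}(i_{k+3}-i_k)^{-2}\geq c\,\Lambda^2\,\frac{(n-3)^3d^3}{R^2}.
\]
Thus in all cases $nd\leq CR\Lambda^{-2/3}+3d$.

Take $\Lambda=A2^{j/8}$, and discard those $\rho$ for which one of the half-disks $B^+(\pm\rho,d_j)$ meets a bad box. Summed over $j$, the discarded measure is at most $C(A^{-2/3}+\epsilon_0)R$. This is at most $R/8$ for suitable $A$ and $\epsilon_0$. Each half-disk is covered by three boxes, so \eqref{eq:G1} holds for the remaining $\rho$.

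\smallskip\noindent
\emph{Step 2. Thin annuli.}
For $j\geq1$ with $d_j\leq3R$, let $\mu_j(s)$ be the integral of $\omega$ over $S_s\cap\{d_j/2<y<4d_j\}$, and let $\mu_j(s)=0$ for $s\leq0$. If $\rho$ satisfies \eqref{eq:G1}, then
\[
\int_{\rho-3d_j}^{\rho+3d_j}\mu_j(s)\,ds\leq C2^{j/8}d_j^{1/2},
\]
because the region of integration lies in $B^+(\rho,16d_j)\cup B^+(-\rho,16d_j)$.

Divide $[2R,3R]$ into at most $CR/d_j$ intervals of length at most $d_j$. On each interval containing such a $\rho$, the Hardy--Littlewood maximal inequality shows that
\begin{equation}\label{eq:G2}
\mu_j(\rho)+\sup_{0<s\leq d_j}\frac1s\int_{\rho-s}^{\rho+s}\mu_j\leq A'2^{j/4}d_j^{-1/2}
\end{equation}
holds outside a set of measure $C2^{-j/8}d_j/A'$. For $A'$ large, all these exceptional sets together have measure at most $R/8$. Let $\G$ be the set of $\rho$ satisfying \eqref{eq:G1} and all the inequalities \eqref{eq:G2}.

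\smallskip\noindent
\emph{Step 3. The estimates.}
Let $\rho\in\G$. The part of $S_\rho^+$ where $y\leq2h$ has length at most $Ch$, and $Nh=h^{-1/2}$. So
\[
\int_{S_\rho^+}\omega\,dl\leq CNh+\sum_j\mu_j(\rho)\leq Ch^{-1/2}.
\]
Now let $z\in S_\rho^+$, and choose $j$ with $d_j\leq\max\{y,h\}<2d_j$. We apply \eqref{eq:split} with $d=d_j$ and with $b$ the nearer of the points $\pm\rho$. By \eqref{eq:G1}, the sum in \eqref{eq:split} is at most $Ch^{-1/2}$.

In the last integral of \eqref{eq:split}, the region $|z-z'|<h$ contributes at most $CNh$. The rest consists of at most $j$ dyadic annuli about $z$, in which $d_j/2<y'<4d_j$. By \eqref{eq:G2}, each of them contributes at most $C2^{j/4}d_j^{-1/2}=C2^{-j/4}h^{-1/2}$. Together with \eqref{eq:om0}, this proves \eqref{eq:good}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:vort}}
\emph{Step 1. The pointwise bound.}
The sets $\G_1=\G\cap[2R,5R/2]$ and $\G_2=\G\cap[5R/2,3R]$ both have measure at least $R/4$. Define the Lipschitz cutoff
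\[
\vartheta(z)=\frac{|\G_1\cap[0,|z|]|}{|\G_1|}.
\]
It vanishes on $B_{2R}$ and equals $1$ outside $B_{5R/2}$, and its gradient is carried by good circles. Testing \eqref{eq:vort} with $\vartheta^2\omega$ and using \eqref{eq:good}, we get
\begin{align*}
\int_\Pi\vartheta^2|\nabla\omega|^2\,dz&\leq C\int_\Pi\omega^2\big(|\nabla\vartheta|^2+|u||\nabla\vartheta|\big)\,dz\\
&\leq CNh^{-1/2}\big(R^{-1}+h^{-1/2}\big)\leq\frac{CN}h .
\end{align*}
Hence there is $\rho\in\G_2$ with
\begin{equation}\label{eq:gradcircle}
\int_{S_\rho^+}|\nabla\omega|^2\,dl\leq\frac{CN}{hR}.
\end{equation}
Since $\omega$ vanishes at the ends of $S_\rho^+$,
\[
\sup_{S_\rho^+}\omega^3\leq C\int_{S_\rho^+}\omega\,dl\int_{S_\rho^+}|\nabla\omega|^2\,dl\leq\frac{CN}{h^{3/2}R}=\frac{CN^2}R .
\]
By the maximum principle, the same bound holds in $\Pi\setminus B_{3R}$. Thus $\nu(R)=RN(R)$ satisfies
\[
\nu(3R)\leq C\nu(R)^{2/3}+1
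\]
for all large $R$. It follows that $\nu$ is bounded along a geometric sequence. As $N$ is monotone, $N(R)\leq C/R$ for all $R\geq1$.

\smallskip\noindent
\emph{Step 2. The flux into the axis.}
Now $h$ is comparable to $R^{2/3}$. On the circle chosen in Step 1, \eqref{eq:good} and \eqref{eq:gradcircle} give
\[
\int_{S_\rho^+}\big(\omega|u|+|\nabla\omega|\big)\,dl\leq CR^{-2/3}.
\]
We integrate \eqref{eq:vort} over the part of $\Pi$ between two such circles, and let the outer one tend to infinity. This yields $\int_{|x|>3R}\partial_y\omega(x,0)\,dx\leq CR^{-2/3}$. By Proposition \ref{prop:Mor},
\begin{equation}\label{eq:Qall}
Q_a[\omega_1]\leq C|a|^{-2/3}\qquad(|a|\geq2).
\end{equation}

\smallskip\noindent
\emph{Step 3. The circulation.}
Let $R\geq8$, and let $\mu$ be the restriction of $\omega$ to $B_R^+\setminus B_{R/2}$. Then $0\leq Q_a[\mu]\leq Q_a[\omega_1]$. We bound $\int_\R Q_a[\mu]\,da$ in three ranges.
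\begin{itemize}
\item For $|a|\leq2$, \eqref{eq:Tup} gives $Q_a[\mu]\leq CR^{-2}(\int\mu)^2\leq C\n\omega_{L^2}^2$.
\item The range $2\leq|a|\leq10R$ contributes at most $CR^{1/3}$, by \eqref{eq:Qall}.
\item The range $|a|\geq10R$ contributes at most $C$, by Lemma \ref{lem:kernel}(3) and Proposition \ref{prop:Mor}.
\end{itemize}
Lemma \ref{lem:kernel}(2) now gives $(\int\mu)^2\leq CR^{4/3}$. A dyadic summation finishes the proof. \qed

\section{Decay of the velocity}\label{sec:vel}
The following theorem contains all the estimates of Theorem \ref{thm:main}. It involves no smallness assumption.

\begin{thm}\label{thm:velocity}
Let $f\in C_c^\infty(\R^2)$ be symmetric, and let $u$ be a symmetric $D$-solution of \eqref{eq:NS}. Suppose that $\omega$ does not change sign in $\Pi\setminus B_{R_0}$ for some $R_0$. Then \eqref{eq:rates} holds, and $\int|\nabla u|^2\,dz=\int f\cdot u\,dz$. If $F\neq0$, then \eqref{eq:sharp} holds as well.
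\end{thm}

By the reflection $x\mapsto-x$ and the scaling
\begin{equation}\label{eq:scaling}
u\mapsto\lambda u(\lambda\,\cdot),\qquad f\mapsto\lambda^3f(\lambda\,\cdot),
\end{equation}
we may continue to assume \eqref{H}.

\subsection{Vorticity on high streamlines}
We state the key proposition with a general exponent, because it is also used to prove \eqref{eq:sharp}.

\begin{prop}\label{prop:conf}
Let $0<\beta\leq2/3$, and suppose that $\int_{B_R^+}|\omega|\,dz\leq CR^\beta$ for all $R\geq1$. Put $\sigma=2\beta/(2+\beta)$. Then
\begin{gather}
\omega\leq C\psi^{-2/\beta}\quad\text{in }\Pi\cap\{\psi>0\},\qquad|\psi|\leq Cy^\sigma\quad\text{in }\Pi,\label{eq:conf}\\
\int_{B^+(b,\ell)}y\,\omega_1\,dz\leq C\ell^{1+\sigma}\qquad(b\in\R,\ \ell\geq1).\label{eq:local}
\end{gather}
\end{prop}

Let $s_0=1+\sup_{B_1}|\psi|$. For $s\geq s_0$, the closure of $\Pi\cap\{\psi>s\}$ is disjoint from the connected set
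\[
\Sigma=\overline{B_1^+}\cup\{y=0\}.
\]
The first lemma gives an alternative. After crossing enough streamlines, either the maximum of the vorticity has been halved, or the vorticity is constant up to a factor.

\begin{lemm}\label{lem:alt}
Under the assumption of Proposition \ref{prop:conf}, there is $K>0$ with the following property. Let $s\geq s_0$, let $\U$ be a component of $\Pi\cap\{\psi>s\}$, and let $t=\sup_\U\omega>0$. Let $\U'\subset\U$ be a component of $\Pi\cap\{\psi>s+Kt^{-\beta/2}\}$. Then either $\omega\leq t/2$ throughout $\U'$, or $\omega\geq t/4$ throughout $\U'$.
\end{lemm}

\begin{proof}
Put $\ell=Kt^{-\beta/2}$. Suppose that there are $z_1,z_2\in\U'$ with $\omega(z_1)>t/2$ and $\omega(z_2)<t/4$. We show that $K$ must then be bounded.

\smallskip\noindent
\emph{Step 1. A closed curve.}
Recall that $\omega\to0$ at infinity. By the maximum principle, the component of $\overline\Pi\cap\{\omega>t/2\}$ containing $z_1$ meets $\Sigma$. The component of $\overline\Pi\cap\{\omega<t/4\}$ containing $z_2$ also meets $\Sigma$. If it is bounded, this follows from the minimum principle. If it is unbounded, it contains the distant part of the axis.

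So $z_1$ and $z_2$ are joined to $\Sigma$ by two disjoint arcs, a high arc on which $\omega>t/2$ and a low arc on which $\omega<t/4$. Join $z_1$ to $z_2$ by a simple arc in $\U'$. Shorten the high and low arcs so that they meet this arc and $\Sigma$ only at their ends. Closing up within $\Sigma$, we obtain a piecewise smooth Jordan curve in $\overline\Pi$. It consists of a high arc, an arc in $\U'$, a low arc and an arc in $\Sigma$. Let $\mathcal R$ be its interior.

\smallskip\noindent
\emph{Step 2. The cost of crossing the high arc.}
Choose $\xi\in C_c^\infty(s,s+\ell)$ with $0\leq\xi\leq1$, $|\xi'|\leq C/\ell$ and $\int\xi^2\geq\ell/2$. The function $\zeta=\xi(\psi)\mathbf 1_\U$ is smooth and satisfies $u\cdot\nabla\zeta=0$. It vanishes on $\U'$ and near $\Sigma$.

Let $\Phi$ be smooth, equal to $0$ below $t/4$ and to $1$ above $t/2$, with $t|\Phi'|+t^2|\Phi''|\leq C$. By \eqref{eq:vort},
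\[
\div\big(\zeta^2\Phi(\omega)u-\zeta^2\Phi'(\omega)\nabla\omega\big)=-\nabla\big(\zeta^2\Phi'(\omega)\big)\cdot\nabla\omega .
\]
Integrate this over $\mathcal R$. Only the high arc contributes to the boundary flux, and its contribution is $\pm\int\zeta^2\,d\psi$. The form $\zeta^2d\psi$ is the differential of $\mathbf 1_\U\int_s^\psi\xi^2$, and the arc runs from $\Sigma$ to $\U'$. The flux therefore equals $\pm\int\xi^2$, and we get
\[
\frac\ell2\leq C\int_{\Pi\cap\{\omega>t/4\}}\big(t^{-2}\zeta^2|\nabla\omega|^2+|\nabla\zeta|^2\big)\,dz .
\]

\smallskip\noindent
\emph{Step 3. The available dissipation.}
Test \eqref{eq:vort} with the compactly supported function $\zeta^2(\omega-t/4)_+$. The transport term vanishes, because $\div(\zeta^2u)=0$. Since $\omega\leq t$ on $\U$,
\[
\int_{\Pi\cap\{\omega>t/4\}}\zeta^2|\nabla\omega|^2\,dz\leq4t^2\int_{\Pi\cap\{\omega>t/4\}}|\nabla\zeta|^2\,dz .
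\]
By Theorem \ref{thm:vort}, $\{\omega>t/4\}\subset B_R$ with $R=C/t\geq1$. Hence
\begin{equation}\label{eq:band}
\ell^3\leq C\int_{B_R^+\cap\{s<\psi<s+\ell\}}|u|^2\,dz .
\end{equation}
To bound the right side, test $-\Delta\psi=\omega$ on $\Pi$ with $\chi_R\min\{(\psi-s)_+,\ell\}$. The integral in \eqref{eq:band} is then at most
\[
\ell\int_{B_{2R}^+}|\omega|\,dz+\frac{C\ell}R\int_{B_{2R}^+}|u|\,dz\leq C\ell R^\beta .
\]
Here we used $|u(z)|\leq\int_\Pi|\omega(z')||z-z'|^{-1}dz'$ and $\beta<1$. Thus $\ell^2\leq Ct^{-\beta}$, which is false for large $K$.
\end{proof}

The second lemma shows that a region of almost constant vorticity cannot rise far above its bounding streamline.

\begin{lemm}\label{lem:core}
There is $\Lambda\geq4$ with the following property. Let $s\geq s_0$ and $t>0$, and let $\U$ be a component of $\Pi\cap\{\psi>s\}$ on which $t/4\leq\omega\leq t$. Then $\psi\leq\Lambda s$ on $\U$.
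\end{lemm}

\begin{proof}
The set $\U$ is bounded, since $\omega\to0$ at infinity. Let $P=\psi(z_*)$ be the maximum of $\psi$ on $\U$. We may assume $P\geq4s$. Put $\ell=(P/t)^{1/2}$.

The set $\U$ contains no disk of radius $4\ell$. Otherwise $-\Delta\psi\geq t/4$ would give $\psi\geq s+P$ at the center of that disk.

The function $(\psi-s)\mathbf 1_\U+t|z-z_*|^2/4$ is subharmonic on $\R^2$. Its mean value inequality on $B(z_*,\ell)$ shows that $|\U\cap B(z_*,\ell)|\geq\pi\ell^2/2$. The part of this set where $y\leq\ell/2$ has area at most $\ell^2$. Hence the convex set
\[
\mathcal D=B(z_*,20\ell)\cap\{y>\ell/2\}
\]
meets $\U$, and $\int_{\mathcal D}\omega_1\,dz\geq ct\ell^2=cP$.

On $\mathcal D\times\mathcal D$ we have $G\geq c$. By \eqref{eq:om0}, $\psi\geq cP-C$ on $\mathcal D$. If $cP-C>s$, then $\mathcal D\subset\U$ by connectedness. This is impossible, because $\mathcal D$ contains a disk of radius $4\ell$. Therefore $cP\leq s+C\leq Cs$.
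\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}]
Since $\omega$ is bounded, it suffices to prove the first inequality of \eqref{eq:conf} at points $z_0$ where $P:=\psi(z_0)\geq2\Lambda s_0$. Suppose that $\omega(z_0)\geq AP^{-2/\beta}$ with $A$ large.

For $s<P$, let $\U_s$ be the component of $\Pi\cap\{\psi>s\}$ containing $z_0$, and let $t(s)=\sup_{\U_s}\omega\geq\omega(z_0)$. Starting from $s_1=P/(2\Lambda)$, define
\[
s_{k+1}=s_k+Kt(s_k)^{-\beta/2},
\]
and continue as long as $t(s_{k+1})\leq t(s_k)/2$. The increments grow geometrically, and each is at most $K\omega(z_0)^{-\beta/2}$. Their sum is therefore at most $CKA^{-\beta/2}P$. For $A$ large, all the $s_k$ stay below $P/\Lambda$.

Since $t(s_k)\geq\omega(z_0)$, the halving must fail at some step $k$. Lemma \ref{lem:alt} then gives $t(s_k)/4\leq\omega\leq t(s_k)$ on $\U_{s_{k+1}}$. Lemma \ref{lem:core} gives $P\leq\Lambda s_{k+1}<P$, a contradiction. This proves the bound for $\omega$.

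Next, note that $\sigma-2=-2\sigma/\beta$. On $\{\psi>Ay^\sigma\}$ we therefore have, for $A$ large,
\[
-\Delta\psi\leq CA^{-2/\beta}y^{\sigma-2}\leq A\sigma(1-\sigma)y^{\sigma-2}=-\Delta(Ay^\sigma).
\]
So $(\psi-Ay^\sigma)_+$ is subharmonic in $\Pi$, vanishes on the axis, and is $o(|z|)$. It is zero by the Phragm\'en--Lindel\"of theorem. The lower bound for $\psi$ follows from \eqref{eq:om0}.

Finally, $G(b+i\ell,z')\geq cy'/\ell$ for $z'\in B^+(b,\ell)$. Thus \eqref{eq:local} follows from \eqref{eq:om0} and the bound for $\psi(b+i\ell)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:velocity}}
By Theorem \ref{thm:vort}, Proposition \ref{prop:conf} applies with $\beta=2/3$ and $\sigma=1/2$. The bounds for $\omega$ and $\psi$ in \eqref{eq:rates} are therefore established.

\smallskip\noindent
\emph{Step 1. The velocity.}
Let $z\in\Pi$ with $r=|z|$ large. Apply \eqref{eq:split} with $b=x$ and $d=\max\{y,r^{2/3}\}$. By \eqref{eq:local}, the sum is at most $Cd^{-1/2}\leq Cr^{-1/3}$. On the set $B=B^+(z,d/2)$ we have $0\leq\omega\leq C/r$.

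If $d=r^{2/3}$, the last integral in \eqref{eq:split} is thus at most $Cr^{-1/3}$.

If $d=y$, put $\Gamma=\int_B\omega\,dz'$. Since $G\geq c$ on $B\times B$, we have $\psi\geq c\Gamma-C$ on $B$. By \eqref{eq:conf}, $\sup_B\omega\leq C\min\{r^{-1},\Gamma^{-3}\}$. Consequently
\[
\int_B\frac{\omega(z')}{|z-z'|}\,dz'\leq C\Big(\Gamma\sup_B\omega\Big)^{1/2}\leq C\big(\min\{\Gamma/r,\Gamma^{-2}\}\big)^{1/2}\leq Cr^{-1/3}.
\]
With \eqref{eq:om0}, this gives $|u(z)|\leq Cr^{-1/3}$.

\smallskip\noindent
\emph{Step 2. The Dirichlet integral.}
Theorem \ref{thm:vort} and a dyadic summation give $\int_{|z|>r}\omega^2\,dz\leq Cr^{-1/3}$. Apply the identity
\[
\n{\nabla v}_{L^2}^2=\n{\curl v}_{L^2}^2+\n{\div v}_{L^2}^2
\]
to $v=(\chi_\rho-\chi_{r/2})u$, and let $\rho\to\infty$. Using Step 1, we obtain the last bound in \eqref{eq:rates}. With $v=\chi_\rho u$ we obtain $\n{\nabla u}_{L^2}=\n\omega_{L^2}$.

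Now test \eqref{eq:vort} with $\chi_\rho\psi$. The cutoff errors are bounded by
\[
C\int_{B_{2\rho}\setminus B_\rho}|\omega|\Big(\frac{|\psi||u|+|u|}\rho+\frac{|\psi|}{\rho^2}\Big)dz\leq C\rho^{-1/6}.
\]
Hence $\int\omega^2\,dz=\int g\psi\,dz=\int f\cdot u\,dz$.

\smallskip\noindent
\emph{Step 3. Optimality of the exponent.}
Suppose that $|u|\leq C(1+|z|)^{-\alpha}$ for some $\alpha\in(1/3,1)$. We show that $F=0$.

By Stokes' theorem and \eqref{H}, the assumption of Proposition \ref{prop:conf} holds with $\beta=1-\alpha<2/3$. Then $\sigma<1/2$. For $1\leq\ell\leq2R$, cover the layer $B_{2R}\cap\{\ell<y\leq2\ell\}$ by $CR/\ell$ half-disks of radius $3\ell$. By \eqref{eq:conf} and \eqref{eq:local}, the integral of $|\psi\omega|$ over this layer is at most $CR\ell^{2\sigma-1}$. Hence, for every $\ell_0\geq1$,
\[
\int_{B_R^+}|u|^2\,dz\leq C\int_{B_{2R}^+}\Big(|\psi\omega|+\frac{\psi^2}{R^2}\Big)dz\leq C\big(\ell_0^\sigma R^\beta+R\ell_0^{2\sigma-1}+R^{2\sigma}\big).
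\]
Letting $R\to\infty$ and then $\ell_0\to\infty$, we find $\int_{B_R}|u|^2\,dz=o(R)$.

Finally, test \eqref{eq:NS} with the solenoidal field $(\partial_y,-\partial_x)(y\chi_R)$, which equals $e_1$ on $B_R$. This gives
\[
|F|\leq C\int_{B_{2R}\setminus B_R}\Big(\frac{|u|^2}R+\frac{|u|}{R^2}\Big)dz\to0\qquad(R\to\infty).
\]
So $F=0$, and \eqref{eq:sharp} follows. \qed

\section{The sign condition and existence}\label{sec:proof}
Let $f$ be as in Theorem \ref{thm:main}. After a reflection we may assume $F>0$. Since $\int_\Pi yg\,dz=F/2$, we have
\[
Gg(z)=\frac{Fy}{2\pi|z|^2}+O\Big(\frac y{|z|^3}\Big)\qquad(|z|\to\infty).
\]
By the scaling \eqref{eq:scaling}, we may therefore assume that
\begin{equation}\label{eq:normal}
\supp f\subset B_1,\qquad Gg\geq cy\quad\text{on }S_1^+ .
\end{equation}

\subsection{Small flows have vorticity of one sign}

\begin{lemm}\label{lem:sign}
There are $L\geq1$ and $\eta\in(0,1)$, depending only on $f$, with the following property. Let $u$ be a symmetric $D$-solution of \eqref{eq:gen} with the force $\delta f$, where $\delta>0$. If $\varepsilon\leq\eta$ and $\tau\n u_{L^4(B_L)}\leq\eta$, then \eqref{H} holds.
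\end{lemm}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\varepsilon_k\to0$ and $\tau_ku_k\to0$ in $L^4_{\rm loc}$. The odd functions $w_k=\delta_k^{-1}\curl u_k$ solve
\[
-\Delta w_k+\tau_ku_k\cdot\nabla w_k+\varepsilon_kw_k=g,\qquad\n{\nabla w_k}_{L^2}\leq\n f_{L^2}.
\]
By interior estimates they are bounded in $W^{2,3}_{\rm loc}$. A subsequence therefore converges in $C^1_{\rm loc}$. The limit is an odd solution of $-\Delta w=g$ with $\nabla w\in L^2$, so it equals $Gg$ in $\Pi$.

By \eqref{eq:normal}, $w_k\geq0$ on $S_1^+$ for large $k$. The maximum principle gives $w_k\geq0$ in $\Pi\setminus B_1$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We use two published results on solutions of the unforced steady equations in an exterior domain with finite Dirichlet integral. First, such a solution converges uniformly to a constant at infinity \cite{KPR}. Second, by the first basic estimate of \cite{GKR}, there is an absolute constant $C_*$ such that
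\begin{equation}\label{eq:GKR}
|\bar u(r_1)-\bar u(r_2)|\leq C_*\Big(1+\frac1{r_1\max\{|\bar u(r_1)|,|\bar u(r_2)|\}}\Big)\n{\nabla u}_{L^2(r_1<|z|<r_2)}.
\end{equation}

\smallskip\noindent
\emph{Step 1. Every solution obeys the estimates.}
Let $u$ be a symmetric $D$-solution satisfying \eqref{eq:EI}. By Theorem \ref{thm:velocity}, it suffices to check \eqref{H}. In case (2) we have $g\geq0$ in $\Pi$, and \eqref{H} follows from the maximum principle.

In case (1), put $q=|\bar u(1)|$ and $D=\n{\nabla u}_{L^2}$. By \eqref{eq:EI} and the Poincar\'e inequality, $D^2\leq C\delta(q+D)$. Taking $r_1=1$ and $r_2\to\infty$ in \eqref{eq:GKR}, we get
\[
q^2\leq C_*(1+q)D\leq C(1+q)\big((\delta q)^{1/2}+\delta\big).
\]
Hence $q+D\to0$ as $\delta\to0$, uniformly over all such solutions. Since $\n u_{L^4(B_L)}\leq C(q+D)$, Lemma \ref{lem:sign} applies if $\delta_0$ is small.

\smallskip\noindent
\emph{Step 2. Damped solutions.}
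Let $0<\varepsilon\leq\eta$. Consider \eqref{eq:gen} with the force $\delta f$ and with
\[
\tau=\min\Big\{1,\frac\eta{\n u_{L^4(B_L)}}\Big\}\quad\text{in case (1)},\qquad\tau=1\quad\text{in case (2)}.
\]
The number $\tau$ depends continuously on $u$ under weak convergence in $H^1(\R^2)$, and the nonlinear term does not contribute to the energy. The Galerkin method, in the space of symmetric solenoidal $H^1(\R^2)$ fields, thus gives a weak solution $u^\varepsilon$ with
\begin{equation}\label{eq:EIeps}
\n{\nabla u^\varepsilon}_{L^2}^2+\varepsilon\n{u^\varepsilon}_{L^2}^2\leq\delta\int f\cdot u^\varepsilon\,dz .
\end{equation}
By interior regularity, $u^\varepsilon$ is smooth and tends to zero at infinity. It satisfies \eqref{H}, by Lemma \ref{lem:sign} in case (1) and by the maximum principle in case (2).

The constants below depend only on $f$. Summing \eqref{eq:impulse} over dyadic annuli gives $m^2\leq C\mathcal M$. In view of \eqref{eq:M}, this implies $\tau m^2\leq C(\delta+\delta^2)$. Lemma \ref{lem:BS} and \eqref{eq:Hardy} give $\n{u^\varepsilon}_{L^4(B_L)}\leq C(m+\delta)$. Hence
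\begin{equation}\label{eq:apriori}
\tau\n{u^\varepsilon}_{L^4(B_L)}^2\leq C(\delta+\delta^2).
\end{equation}
If $\tau<1$, the left side is larger than $\eta^2$. This is impossible for small $\delta_0$. So $\tau=1$ in both cases.

\smallskip\noindent
\emph{Step 3. Removing the damping.}
By \eqref{eq:apriori} and \eqref{eq:EIeps}, the family $u^\varepsilon$ is bounded in $H^1_{\rm loc}$, and $\nabla u^\varepsilon$ is bounded in $L^2$. Moreover $\mathcal M$ is bounded independently of $\varepsilon$. Thus \eqref{eq:mean} and \eqref{eq:impulse} give
\[
|\bar u^\varepsilon(r)|\leq C(\delta,f)\,r^{-1/2}\qquad(r\geq1).
\]
Along a sequence $\varepsilon\to0$, the fields $u^\varepsilon$ converge weakly in $H^1_{\rm loc}$ to a symmetric weak solution $u$ of the first two equations of \eqref{eq:NS} with the force $\delta f$. This solution is smooth and satisfies \eqref{eq:EI}, and $\bar u(r)\to0$ as $r\to\infty$. By \cite{KPR} it converges uniformly at infinity, and the limit must be zero. Hence $u$ is the required $D$-solution. \qed

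\end{document}
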